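\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Crit}{Crit}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\Aff{\mathbb{A}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\OO{\mathcal{O}}
\newcommand\LL{\mathcal{L}}

\title[Polarized varieties with two hyperplane sections]{The arithmetic Shafarevich conjecture: Finiteness of polarized varieties with two hyperplane sections}
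\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G35, 14G05, 14D05, 11J87}
\keywords{Shafarevich conjecture, Lang--Vojta conjecture, good reduction, moduli spaces, Subspace Theorem, Mellin transform}

\begin{document}

\begin{abstract}
We prove a version of the arithmetic Shafarevich conjecture which applies to arbitrary smooth projective varieties. Over a ring of $S$-integers there are only finitely many such varieties with given Hilbert polynomial, equipped with two smooth transversal hypersurface sections of a given large degree, provided that over the number field the pencil spanned by these sections has only nodes. No Torelli theorem and no map to an abelian variety is needed. The proof combines the Subspace Theorem with an irreducibility property of Mellin transforms.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $S$ be a finite set of places of $K$ containing the infinite ones. Faltings \cite{Fal83} showed that only finitely many curves of a given genus $g\geq 2$ over $K$ have good reduction outside $S$. The arithmetic Shafarevich conjecture asks for the same conclusion for canonically polarized varieties with a given Hilbert polynomial. It is open already for surfaces.

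Over complex function fields the corresponding statement is false. Javanpeykar, Sun and Zuo \cite{JSZ} recovered finiteness by prescribing sufficiently many fibres of a family; see also \cite{JLSZ}. Their goal was arithmetic: they deduced that finiteness over number fields, whenever it holds, extends to finitely generated fields.

This paper proves a finiteness theorem over number fields. It also involves an extra datum, namely two hyperplane sections with good reduction. The sections are not prescribed. They vary together with the variety, and the variety is arbitrary.

\subsection{Main result}
Fix an integer $N$ and a polynomial $h\in\QQ[t]$ of degree $n\geq 2$.

\begin{definition}\label{def:marked}
A \emph{marked variety} over a scheme $R$ is a triple $(X,s_0,s_\infty)$ as follows. The closed subscheme $X\subset \PP^N_R$ is smooth over $R$, with geometrically connected fibres of Hilbert polynomial $h$. The linear forms $s_0,s_\infty$ have coefficients in $\OO(R)$, and
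\[
D_0=X\cap\{s_0=0\},\qquad D_\infty=X\cap\{s_\infty=0\},\qquad D_0\cap D_\infty
\]
are smooth over $R$ of relative dimensions $n-1$, $n-1$ and $n-2$. An isomorphism of marked varieties is an isomorphism of the triples $(X,D_0,D_\infty)$.
\end{definition}

A marked variety over a field of characteristic zero is \emph{nodal} if, over the algebraic closure, the members $X\cap\{s_0=ws_\infty\}$ of its pencil have at worst ordinary double points. For every $X$, a general pair $(s_0,s_\infty)$ is nodal.

\begin{theorem}[Shafarevich conjecture with two sections]\label{thm:main}
Consider the marked varieties over $\OO_{K,S}$ such that
\begin{enumerate}
\item $\omega_{X/\OO_{K,S}}(2)$ is ample and $\mathrm H^0(X_K,\omega_{X_K}(1))\neq 0$, and
\item the generic fibre is nodal.
\end{enumerate}
Their generic fibres fall into finitely many $K$-isomorphism classes.
\end{theorem}

Condition (1) holds, for instance, for every embedding of a Calabi--Yau variety. It holds for every $X$ after a Veronese embedding, which gives the following statement.

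\begin{corollary}\label{cor:all}
Let $m\geq n+1$. Consider all smooth $X\subset\PP^N_{\OO_{K,S}}$ with geometrically connected fibres of Hilbert polynomial $h$, together with two sections of $\OO_X(m)$ whose zero schemes $D_0,D_\infty$ are smooth and transversal over $\OO_{K,S}$ and span a nodal pencil over $K$. The triples $(X,D_0,D_\infty)_K$ fall into finitely many $K$-isomorphism classes.
\end{corollary}

We stress that condition (2) concerns the generic fibre only. Modulo a prime outside $S$, the singular members of the pencil may collide and acquire arbitrary isolated singularities.

The heart of the paper is a theorem that does not use (2). The singular members of the pencil are the roots of a monic polynomial $\Delta(w)$, the \emph{discriminant} of the marked variety (Section \ref{sec:disc}). Multiplying $s_0$ by a unit multiplies all roots by that unit; we call this a rescaling. We say that a marked variety in characteristic zero \emph{has vanishing cohomology} if $b_{n-1}(D_0)>b_{n-1}(X)$.

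\begin{theorem}[Finiteness of discriminants]\label{thm:disc}
Up to rescaling, only finitely many polynomials occur as the discriminant of a marked variety over $\OO_{K,S}$ whose generic fibre has vanishing cohomology.
\end{theorem}

If the roots of $\Delta$ were assumed to stay distinct modulo every prime outside $S$, this would follow from the $S$-unit equation, as in the theorem of Birch--Merriman \cite{BM}. Here the only visible constraint on $\Delta$ is that its constant term is a unit, and such polynomials are Zariski dense among all monic polynomials. The finiteness is forced by the good reduction of $X$ and of $D_0\cap D_\infty$. All our results are ineffective.

\subsection{Motivation and earlier work}
Bases of maximally varying families of log canonically polarized pairs are of log general type; see Wei--Wu \cite{WW}. The Lang--Vojta conjecture therefore predicts that the moduli space of marked varieties satisfying (1) has finitely many integral points outside a nowhere dense closed subset which is independent of $K$ and $S$. Theorem \ref{thm:main} proves this, with the non-nodal locus as the exceptional set.

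The earlier results in higher dimension that we know of use a period map with finite fibres or a map to an abelian variety.
\begin{enumerate}
\item Andr\'e \cite{Andre} and Javanpeykar--Loughran \cite{JL} reduce to Faltings's theorem, using Kuga--Satake varieties and intermediate Jacobians respectively.
\item Lawrence--Venkatesh \cite{LV} prove non-density for hypersurfaces of large dimension and degree. Ellenberg--Lawrence--Venkatesh \cite{ELV} prove that integral points are sparse when the period map is quasi-finite.
\item Lawrence--Sawin \cite{LS} prove finiteness for hypersurfaces in abelian varieties, and Kr\"amer--Maculan \cite{KM} for a large class of very irregular varieties.
\end{enumerate}
In Theorem \ref{thm:main} the varieties $X$ may be simply connected, and their Hodge structures may be constant.

\subsection{Application to canonically polarized varieties}
Our theorem shows that the arithmetic Shafarevich conjecture is equivalent to a uniform Bertini theorem over rings of integers.

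\begin{corollary}\label{cor:bertini}
Let $r\geq1$ and $m\geq n+1$. Let $\mathcal X$ be a set of smooth closed subschemes of $\PP^N_{\OO_{K,S}}$, with geometrically connected fibres of Hilbert polynomial $h$ and with $\OO_X(1)\cong\omega_{X/\OO_{K,S}}^{\otimes r}$. The following are equivalent.
\begin{enumerate}
\item The generic fibres of the members of $\mathcal X$ fall into finitely many $K$-isomorphism classes.
\item There is one ring $\OO_{K',S'}\supset\OO_{K,S}$ over which every $X\in\mathcal X$ has two sections of $\OO_X(m)$ as in Corollary \ref{cor:all}.
\end{enumerate}
\end{corollary}

\subsection{An open problem}
We do not prove the conjecture for unmarked varieties, nor do we know whether the nodal condition can be dropped from Theorem \ref{thm:main}. Dropping it would have strong consequences. Let $F$ be a nonsingular form of degree $d\geq n+1$ in $n$ variables, with $d$ invertible, and mark
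\[
X=\{F(x_1,\ldots,x_n)+y^d+z^d=0\}\subset\PP^{n+1}
\]
by $y$ and $z$. Then $\Delta$ is a power of $w^d+1$, whatever $F$ is, and $D_0\cap D_\infty=\{F=0\}$. So the non-nodal case contains the Shafarevich conjecture for these hypersurfaces.

\subsection{A remark on the method}
The Diophantine step (Section \ref{sec:dioph}) is an instance of the method of Corvaja--Zannier \cite{CZ02,CZ04}; see also \cite{Levin}. The idea of first passing to an \'etale cover on which the boundary has many components is not ours; it is used in \cite{CZ02,Fal02,Zannier}. Twisting cohomology by rank one local systems is inspired by \cite{LS}. For Mellin transforms of $\mathcal D$-modules and perverse sheaves see \cite{LoS,GL}. Playing the exponent of a rank one local system against its monodromy goes back to Simpson \cite{Simpson}, and taking critical values as coordinates on moduli to Lyashko and Looijenga \cite{Looijenga}.

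The new point is Theorem \ref{thm:orbit}. When the singular members of a pencil drift apart in $\CC^\times$, the twisted cohomology acquires a distinguished subspace. We show that this subspace has an infinite monodromy orbit in \emph{every} algebraic family, however special. This produces the required covers over every subvariety of the moduli space, without computing any monodromy group.

\begin{con}
We fix embeddings $K\subset\Qbar\subset\CC$. Varieties are integral. On complex varieties, local systems and fundamental groups refer to the analytic topology. For a marked variety we write $D=D_0+D_\infty$ and $u=s_0/s_\infty$.
\end{con}

\section{The parameter space of marked varieties}

The conditions in Definition \ref{def:marked} are open. Hence marked varieties are represented by an open subscheme
\[
P\subset \mathrm{Hilb}^h(\PP^N_\ZZ)\times\Aff^{N+1}\times\Aff^{N+1},
\]
which is of finite type over $\ZZ$.

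\subsection{The discriminant}\label{sec:disc}
Let $(X,s_0,s_\infty)$ be a marked variety over a connected scheme $R$. Let $\Crit\subset X$ be the zero scheme of the section $d\log u$ of $\Omega^1_{X/R}(\log D)$. The residues of this section are $\pm1$, so $\Crit$ is disjoint from $D$. It is therefore proper and affine over $R$, hence finite. It is also flat, being locally cut out by $n$ equations in a smooth scheme of relative dimension $n$.

Let $\mu$ be its degree. We define the discriminant
\[
\Delta(w)=w^\mu+a_1w^{\mu-1}+\dots+a_\mu
\]
to be the characteristic polynomial of multiplication by $u$ on $\OO_{\Crit}$. As $u$ is a unit on $\Crit$, the coefficient $a_\mu$ is a unit. All members of the pencil are smooth along $D_0\cap D_\infty$, so the roots of $\Delta$ correspond exactly to the singular members. In characteristic zero, the marked variety is nodal if and only if $\Crit$ is reduced.

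Replacing $s_0$ by $cs_0$ replaces $a_i$ by $c^ia_i$. Thus the functions
\[
\lambda_i=a_i^\mu/a_\mu^i\qquad(0\leq i\leq\mu,\ a_0=1)
\]
are invariant under rescaling, and $\lambda_0=\lambda_\mu=1$. On each connected component of $P$ with $\mu\geq 2$ they define a morphism $\lambda=(\lambda_1,\ldots,\lambda_{\mu-1})$ to $\Aff^{\mu-1}_\ZZ$. If $\mu\leq1$, we let $\lambda$ be the map to a point.

\subsection{Infinitesimal deformations}
Let $X$ be a smooth complex projective $n$-fold and $D$ a simple normal crossings divisor with $\omega_X(D)$ ample. Since $\bigwedge^pT_X(-\log D)\cong\Omega_X^{n-p}(\log D)\otimes\omega_X(D)^{-1}$, the logarithmic Akizuki--Nakano theorem \cite[\S6]{EV} gives
\begin{equation}\label{eq:nakano}
\mathrm H^{i}\Big(X,\textstyle\bigwedge^pT_X(-\log D)\Big)=0\qquad\text{for } i<p .
\end{equation}

\begin{proposition}[Rigidity]\label{prop:rigid}
The nodal marked varieties over $\CC$ with $\omega_X(2)$ ample and with a given value of $\lambda$ fall into finitely many isomorphism classes.
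\end{proposition}

\begin{proof}
These marked varieties form a scheme of finite type. It suffices to show that the isomorphism class is locally constant along any holomorphic map from a disc $B$ to this scheme. Let $g\colon X\to B$ be the induced family and $t$ the coordinate on $B$. After multiplying $s_0$ by a holomorphic unit we have $a_\mu=1$. Then each $a_i^\mu$ is constant, so the critical values of $u$ are constant.

Locally on $X$, the field $\partial_t$ lifts to a vector field $\eta$, tangent to $D$, with $\langle d\log u,\eta\rangle=0$. Away from $\Crit$, take any logarithmic lift and correct it by a vertical field. Near $\Crit$, the Morse lemma with parameters gives coordinates $(t,x_1,\ldots,x_n)$ in which $u=c+\sum x_i^2$ with $c$ constant, and we take $\eta=\partial_t$.

Put $\mathcal T=T_{X/B}(-\log D)$. The local lifts form a torsor under $\mathcal K=\ker(d\log u\colon\mathcal T\to\OO_X)$. As $d\log u$ is a regular section, the Koszul complex yields a resolution
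\[
0\to\textstyle\bigwedge^n\mathcal T\to\dots\to\bigwedge^3\mathcal T\to\bigwedge^2\mathcal T\to\mathcal K\to0 .
\]
By \eqref{eq:nakano} we have $R^{p-1}g_*\bigwedge^p\mathcal T=0$ for all $p$, and hence $R^1g_*\mathcal K=0$. After shrinking $B$ there is therefore a global lift $\eta$. Its flow identifies the nearby triples $(X,D_0,D_\infty)$.
\end{proof}

\subsection{Twists}
The next lemma is standard; compare \cite{JL}.

\begin{lemma}\label{lem:twist}
Let $P'$ be a scheme of finite type over $\ZZ$. Let $X\to P'$ be a smooth projective family with a relative simple normal crossings divisor $D$, possibly empty and with labelled components, such that $\omega_{X/P'}(D)$ is relatively ample. Among the pairs given by points of $P'(\OO_{K,S})$, each $\Qbar$-isomorphism class contains finitely many $K$-isomorphism classes. Moreover, there is an integer $M\geq1$ such that all $K$-isomorphisms between these pairs extend over $\OO_{K,S}[1/M]$.
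\end{lemma}

\begin{proof}
Isomorphisms preserve the polarization $\omega(D)$, so the Isom scheme $I\to P'\times P'$ is of finite type. Over $\QQ$ it is proper, by uniqueness of log canonical models, and unramified, by \eqref{eq:nakano} with $p=1$. Hence it is finite and unramified over $\ZZ[1/M]$ for some $M$. This gives the last assertion.

It also shows that two geometrically isomorphic pairs become isomorphic over an extension of $K$ of bounded degree, unramified outside $S$ and $M$. By the Hermite--Minkowski theorem these extensions lie in one finite Galois extension $L/K$. A pair with finite automorphism group has finitely many $L/K$-twists.
\end{proof}

\section{Twisted cohomology of a degenerating pencil}\label{sec:twisted}

In this section we work over $\CC$. Its main result is Theorem \ref{thm:orbit}.

\subsection{Starting point: a gap between the singular members}\label{sec:gap}
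Consider a marked variety over a variety $Z$. Let $Y$ be the blow-up of $X$ along $D_0\cap D_\infty$ and let $f\colon Y\to Z\times\PP^1$ be the morphism defined by $u$. Then $Y$ is smooth and projective over $Z$, and $f$ is smooth over $Z\times\{0,\infty\}$. Put $Y^\circ=f^{-1}(Z\times\Gm)$ and let $\pi\colon Y^\circ\to Z$ be the projection.

For a ring $\Lambda$ and $q\in\Lambda^\times$, let $\LL_q$ be the rank one $\Lambda$-local system on $\CC^\times$ with monodromy $q$. We use the same symbol for its pull-backs. By Ehresmann's theorem,
\[
\mathbb H_q=R^n\pi_!\LL_q
\]
is a local system on all of $Z$.

For $0<j<\mu$, let $Z_j\subset Z(\CC)$ be the open set of points $z$ for which some circle $|w|=r$ contains no root of $\Delta_z$ and encloses exactly $j$ roots, counted with multiplicity. For such $z$ define
\[
W_j(z)=\mathrm{im}\Big(\mathrm H^n_c\big(f_z^{-1}\{0<|w|<r\},\LL_q\big)\longrightarrow \mathrm H^n_c(Y^\circ_z,\LL_q)\Big).
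\]
The compact manifolds with boundary $f_z^{-1}\{|w|\leq r\}$ vary smoothly with $z$ and $r$. Hence $W_j(z)$ does not depend on $r$, and $W_j$ is a sub-local system of $\mathbb H_q|_{Z_j}$.

\begin{theorem}[Infinite orbit]\label{thm:orbit}
Let $T$ be a smooth curve carrying a marked variety with vanishing cohomology, and let $0$ be a point at infinity of $T$. Let $v_1\geq\dots\geq v_\mu$ be the valuations at $0$ of the roots of $\Delta$, and assume that $v_j>v_{j+1}$. Let $\Lambda$ be a field of characteristic zero and let $q\in\Lambda$ be transcendental over $\QQ$. Then, for $t$ close to $0$, the subspace $W_j(t)$ has an infinite orbit under $\pi_1(T,t)$.
\end{theorem}

For the rest of this section we \textbf{assume} that the orbit is finite. Both $\mathbb H_q$ and $W_j$ are obtained by extension of scalars from $\QQ(q)$. We replace $T$ by an affine open subset of a finite cover, and $0$ by a point above it, to arrange the following.
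\begin{itemize}
\item For every transcendental $q\in\CC$, the local system $W_j$ extends from a punctured neighbourhood of $0$ to a sub-local system of $\mathbb H_q$ on $T$.
\item The distinct roots of $\Delta$ are regular functions on $T$ with disjoint graphs.
\item A local parameter $t$ at $0$ is regular and \'etale on $T$.
\end{itemize}
From now on $\Lambda=\CC$ and $q$ is transcendental. The sets of integers $I=\{v_1,\ldots,v_j\}$ and $J=\{v_{j+1},\ldots,v_\mu\}$ are disjoint. We call a root \emph{inner} or \emph{outer} according as its valuation lies in $I$ or in $J$.

\subsection{Vanishing cycles}
Let $U\subset T\times\PP^1$ be the complement of the graphs of the roots. By Deligne's theorem, the local system $R^{n-1}f_*\CC$ on $U$ is semisimple.

\begin{lemma}\label{lem:connected}
Some irreducible summand $\mathbb V$ of this local system has nontrivial local monodromy both along an inner root and along an outer root.
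\end{lemma}

\begin{proof}
Suppose not. Fix $t\in T$ and a smooth member $Y_b$ of the pencil over $t$, and put $H=\mathrm H^{n-1}(Y_b,\CC)$. There is then a decomposition $H=A\oplus B$, invariant under the monodromy of this pencil, such that the outer local monodromies act trivially on $A$ and the inner ones act trivially on $B$.

Choose small disjoint discs around the roots, joined to $b$ by disjoint paths. Perturb $(s_0,s_\infty)$ slightly to a Lefschetz pencil. Its singular values lie in the discs, and each disc contains at least one of them because $\Crit$ is flat. Let $E_{\rm in}$ and $E_{\rm out}$ be the subspaces of $H$ spanned by the vanishing cycles from the inner and the outer discs, respectively.

By the local invariant cycle theorem \cite[6.2.9]{BBD}, a class fixed by the monodromy around a disc extends to the preimage of that disc. It is therefore orthogonal to all vanishing cycles from that disc. This gives $E_{\rm out}\subset A^\perp$. The inner monodromies act trivially on $A^\perp\cong B^\vee$, so $A^\perp$ is in turn orthogonal to $E_{\rm in}$. Thus $E_{\rm in}\perp E_{\rm out}$.

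By the Picard--Lefschetz formula, both subspaces are now stable under the monodromy group of the Lefschetz pencil. The vanishing cycles of a Lefschetz pencil are conjugate up to sign. They span a subspace $E$ of dimension $b_{n-1}(D_0)-b_{n-1}(X)$, on which the intersection form is nondegenerate; see \cite[Chapters 2 and 3]{Voisin}. Hence $E_{\rm in}=E=E_{\rm out}$, and so $E=0$. This contradicts our hypothesis.
\end{proof}

Let $\mathcal F$ be the restriction to $T\times\Gm$ of the non-derived direct image of $\mathbb V$. The graphs of the roots form a smooth divisor, so $\mathcal F[2]$ is a simple perverse sheaf. By the decomposition theorem \cite{BBD}, $\mathcal F[1-n]$ is a direct summand of $Rf_*\CC$ over $T\times\Gm$. Let $p\colon T\times\Gm\to T$ be the projection. Then
\[
\mathbb E_q=R^1p_!(\mathcal F\otimes\LL_q)
\]
is a direct summand of $\mathbb H_q$. Let $\mathbb W_q\subset\mathbb E_q$ be the projection of $W_j$. It is a sub-local system on all of $T$.

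\subsection{The local monodromy}

\begin{lemma}\label{lem:eigen}
We have $Rp_*(\mathcal F\otimes\LL_q)=\mathbb E_q[-1]$ and $0\neq\mathbb W_q\neq\mathbb E_q$. Moreover, there is a finite set $C\subset\CC^\times$, independent of $q$, such that the eigenvalues of the monodromy around $0$ lie in $\bigcup_{v\in I}q^vC$ on $\mathbb W_q$, and in $\bigcup_{v\in J}q^vC$ on $\mathbb E_q/\mathbb W_q$.
\end{lemma}

\begin{proof}
As $\mathbb V$ is a summand of a rational local system, its monodromy operators have algebraic eigenvalues. Since $q$ is transcendental, $\mathcal F_t\otimes\LL_q$ has no cohomology on any circle $|w|=r$ that avoids the roots. In particular, $Rp_!$ and $Rp_*$ agree on $\mathcal F\otimes\LL_q$.

Let $A\subset\CC^\times$ be an open annulus centred at the origin; we allow $A=\CC^\times$. The group $\mathrm H^0_c(A,\mathcal F_t\otimes\LL_q)$ vanishes because $\mathcal F_t$ has no sections with finite support. The group $\mathrm H^2_c$ is a space of coinvariants, and vanishes by the previous paragraph. Computing the Euler characteristic, we find
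\begin{equation}\label{eq:euler}
\dim \mathrm H^1_c(A,\mathcal F_t\otimes\LL_q)=\sum_{x\in A}\big(\mathrm{rk}\,\mathbb V-\dim(\mathcal F_t)_x\big).
\end{equation}
This is positive if $\mathbb V$ has nontrivial local monodromy at a root in $A$.

Fix a small $\varepsilon>0$. For $v\in I\cup J$ and $t$ near $0$, the annuli
\[
A_v(t)=\{\varepsilon|t|^v<|w|<\varepsilon^{-1}|t|^v\}
\]
are disjoint, and $A_v(t)$ contains exactly the roots of valuation $v$. Their complement is fibred in circles with no cohomology. Therefore, near $0$,
\[
\mathbb E_q=\bigoplus_{v\in I\cup J}\mathbb E_{q,v},\qquad(\mathbb E_{q,v})_t=\mathrm H^1_c\big(A_v(t),\mathcal F_t\otimes\LL_q\big),
\]
and in the same way $\mathbb W_q=\bigoplus_{v\in I}\mathbb E_{q,v}$. By \eqref{eq:euler} and Lemma \ref{lem:connected}, we have $0\neq\mathbb W_q\neq\mathbb E_q$.

To study $\mathbb E_{q,v}$, substitute $w=t^vw'$. The annulus becomes a fixed annulus $A$, and $\LL_q$ becomes $\LL_{q^v}\boxtimes\LL_q$ in the coordinates $(t,w')$. So the monodromy on $\mathbb E_{q,v}$ is $q^v$ times the monodromy on $\mathrm H^1_c(A,\mathcal F'_t\otimes\LL_q)$, where $\mathcal F'$ is the transported sheaf.

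The singular points of $\mathcal F'_t$ in $A$ converge as $t\to0$. We can thus cut $A$ along a radial segment $\rho$ that avoids them for all small $t$. The exact sequence
\[
\mathrm H^1_c(A\setminus\rho,\mathcal F'_t\otimes\LL_q)\to \mathrm H^1_c(A,\mathcal F'_t\otimes\LL_q)\to \mathrm H^1_c(\rho,\mathcal F'_t\otimes\LL_q)
\]
is compatible with the monodromy in $t$. The local system $\LL_q$ is trivial on $A\setminus\rho$ and on $\rho$, so the first and last terms, together with their monodromy, do not depend on $q$. We take for $C$ the set of their eigenvalues, for all $v$.
\end{proof}

\subsection{The Mellin transform}
Lemma \ref{lem:eigen} characterizes $\mathbb W_q$ by its exponents at $0$. On the de Rham side this forces it to depend rationally on $\log q$, and hence to come from a submodule of a simple $\mathcal D$-module.

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Let $\mathcal M$ be the simple regular holonomic $\mathcal D$-module on $T\times\Gm$ that corresponds to $\mathcal F[2]$. Put $\theta=w\partial_w$ and write $q=e^{-2\pi is}$. The Riemann--Hilbert correspondence commutes with direct images \cite[Chapter 7]{HTT}. By Lemma \ref{lem:eigen}, $\mathcal M/(\theta+s)\mathcal M$ is therefore a regular connection on $T$ whose local system of horizontal sections is $\mathbb E_q$.

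Recall that the exponents at $0$ of a regular connection are the eigenvalues, modulo $\ZZ$, of the residue of $t\partial_t$ on any stable lattice. An exponent $\alpha$ corresponds to the monodromy eigenvalue $e^{-2\pi i\alpha}$.

Choose a countable algebraically closed field $k\subset\CC$ over which $T$, $0$, $t$ and $\mathcal M$ are defined, and which contains all $\alpha$ with $e^{-2\pi i\alpha}\in C$. Then choose $s\in\CC\setminus k$ such that $q$ is transcendental. Let $M$ be the localization of the $k$-form of $\mathcal M$ at the generic point of $T$. It is a simple module over the ring generated by $k(T)$, $\partial_t$, $w^{\pm1}$ and $\theta$. Define
\[
E=k(T)(\theta)\otimes_{k(T)[\theta]}M .
\]
The operator $\partial_t$ acts on $E$ by the Leibniz rule, and $w$ acts bijectively by
\[
w\big(g(\theta)\otimes m\big)=g(\theta-1)\otimes wm .
\]
These two operators commute. If a subspace of $E$ is stable under $\partial_t$ and $w^{\pm1}$, then its preimage in $M$ is a submodule, and that preimage spans it. Hence \emph{the only such subspaces are $0$ and $E$}.

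As $s$ is transcendental over $k$, the substitution $\theta=-s$ identifies $k(T)(\theta)$ with the subfield $k(s)(T)$ of $\CC(T)$. Under this identification, $E_\CC=E\otimes_{k(s)(T)}\CC(T)$ is the generic fibre of $\mathcal M/(\theta+s)\mathcal M$. By regularity, $\mathbb W_q$ corresponds to a subconnection $N_\CC\subset E_\CC$, which is neither $0$ nor $E_\CC$.

By Lemma \ref{lem:eigen}, the exponents of $N_\CC$ lie in $Is+k$ and those of $E_\CC/N_\CC$ lie in $Js+k$. These two sets are disjoint since $s\notin k$. So $N_\CC$ is the largest subconnection of $E_\CC$ all of whose exponents lie in $Is+k$.

This description is invariant under $\Aut(\CC/k(s))$, whose fixed field in $\CC(T)$ is $k(s)(T)$. Hence $N_\CC$ descends to a subconnection $N\subset E$, and $N$ is the largest subconnection of $E$ with exponents in $Is+k$.

Finally, $w$ commutes with $\partial_t$ and is semilinear for the automorphism $s\mapsto s+1$. It thus takes a subconnection with exponents $vs+\alpha$ to one with exponents $v(s+1)+\alpha$. The set $Is+k$ is invariant under $s\mapsto s\pm1$, so $N$ is stable under $w^{\pm1}$. Since $0\neq N\neq E$, this is a contradiction.
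\end{proof}

\section{Integral points on covers with many boundary components}\label{sec:dioph}

We use the Subspace Theorem of Schmidt and Schlickewei in the following form \cite[Corollary 7.2.5]{BG}. For each $v\in S$, let $L_{v,1},\ldots,L_{v,\rho}$ be linearly independent linear forms in $\rho$ variables over $K$, and let $\varepsilon>0$. Then the nonzero $\mathbf x\in\OO_{K,S}^\rho$ with
\[
\prod_{v\in S}\prod_{r=1}^\rho|L_{v,r}(\mathbf x)|_v<\Big(\prod_{v\in S}\max_r|x_r|_v\Big)^{-\varepsilon}
\]
lie in finitely many hyperplanes. Here the absolute values are normalized to satisfy the product formula.

Let $\overline Q$ be a smooth projective variety over $\Qbar$ of dimension $e\geq1$, and let $Q\subset\overline Q$ be the complement of a simple normal crossings divisor. Let $\lambda_1,\ldots,\lambda_m$ be regular functions on $Q$ such that $[1:\lambda_1:\dots:\lambda_m]$ extends to a morphism $\overline Q\to\PP^m$ which is generically finite onto its image. Let $H$ be the pull-back of the hyperplane at infinity. It is nef and big, and is supported on $\overline Q\setminus Q$.

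\begin{proposition}\label{prop:dioph}
There is a constant $R$, depending only on $(\overline Q,H)$, with the following property. Let $Q'\to Q$ be a connected finite \'etale Galois cover, and let $\nu\colon\overline{Q}{}'\to\overline Q$ be the normalization of $\overline Q$ in $Q'$. Assume that the preimage of each component of $H$ has at least $R$ irreducible components. Then, for every number field $K'$ over which these data are defined and every finite set of places $S'$, the set
\[
\{x\in Q'(K') : \lambda_1(x),\ldots,\lambda_m(x)\in\OO_{K',S'}\}
\]
is not Zariski dense in $Q'$.
\end{proposition}

\begin{proof}
Put $d=\deg\nu$ and write $H=\sum h_GG$. Locally analytically, $\nu$ is a quotient of a Kummer cover of a polydisc. Hence, for each $G$, the components of $\nu^{-1}(G)$ are pairwise disjoint. The Galois group permutes them transitively.

\emph{Auxiliary functions.} For $k\geq1$ let $V=\mathrm H^0(\overline{Q}{}',k\nu^*H)$. Its dimension is
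\[
\rho=d\,(H^e)\,k^e/e!+O(k^{e-1}).
\]
Choose a very ample divisor $A$ on $\overline Q$ such that $A-H$ and all $A+G$ are very ample. Put $l=3kh_G$. Filtering the structure sheaf of $l\nu^*G$ gives
\[
h^0(l\nu^*G,k\nu^*H)\leq\sum_{i<l}h^0\big(\nu^*G,\nu^*(kH-iG)\big)\leq l\,h^0\big(\nu^*G,(k+l)\nu^*A\big)\leq c\,d\,k^e+O(k^{e-1}),
\]
where $c$ depends only on $(\overline Q,H)$.

For a component $G'$ of $\nu^{-1}(G)$, let $G'_k$ be the connected component of the scheme $l\nu^*G$ supported on $G'$. There are at least $R$ of these, all conjugate. So vanishing on $G'_k$ imposes at most $cdk^e/R+O(k^{e-1})$ linear conditions on $V$.

A point of $\overline{Q}{}'$ lies on at most $e$ components of $\nu^*H$. Take $R>2e\cdot e!\,c/(H^e)$ and fix $k$ large. Then for every $y\in\overline{Q}{}'(\Qbar)$ there is a basis $\phi_{y,1},\ldots,\phi_{y,\rho}$ of $V$, at least half of whose members vanish on $G'_k$ for all $G'$ through $y$.

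We now view the elements of $V$ as rational functions, and put $\lambda_0=1$. Choose $i=i(y)$ such that all $\lambda_{i'}/\lambda_i$ are regular at $y$. Then $1/\lambda_i$ is a local equation of $\nu^*H$. Thus $\phi\lambda_i^{-k}$ is regular at $y$ for all $\phi\in V$, and $\phi_{y,r}\lambda_i^{2k}$ is regular at $y$ for at least half of the indices $r$. As $k\rho/2\geq1$, the functions
\begin{equation}\label{eq:regular}
\lambda_{i'}/\lambda_i,\qquad\phi/\lambda_i^{k}\quad(\phi\in V),\qquad\lambda_i\prod_{r=1}^\rho\phi_{y,r}
\end{equation}
are all regular on a Zariski open neighbourhood $U_y$ of $y$. Finitely many $U_y$ cover $\overline{Q}{}'$.

\emph{The Subspace Theorem.} We may enlarge $K'$ and $S'$. So assume that these finitely many open sets and bases are defined over $K'$, and that $S'$ contains the infinite places. The complement of $\nu^{-1}(H)$ is proper over $\Aff^m$, so the elements of $V$ are integral over $\Qbar[\lambda_1,\ldots,\lambda_m]$. After scaling, we obtain a basis $\boldsymbol\phi=(\phi_1,\ldots,\phi_\rho)$ of $V$ which takes $S'$-integral values on our set of points.

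Let $x$ be such a point. Put $\|x\|_v=\max_i|\lambda_i(x)|_v$ and $\mathsf H(x)=\prod_{v\in S'}\|x\|_v$. For $v\in S'$, the compact space $\overline{Q}{}'(K'_v)$ is covered by finitely many compact subsets of the sets $U_y(K'_v)$, and the functions \eqref{eq:regular} are bounded on them. Hence there are indices $y_v$, depending on $x$, such that
\[
\prod_{v\in S'}\prod_{r}|\phi_{y_v,r}(x)|_v\ll\mathsf H(x)^{-1},\qquad\prod_{v\in S'}\max_r|\phi_r(x)|_v\ll\mathsf H(x)^{k}.
\]
The implied constants do not depend on $x$, and there are finitely many possibilities for $(y_v)_{v\in S'}$.

Apply the Subspace Theorem with $\varepsilon=1/(2k)$. The points with $\mathsf H(x)$ large lie in the zero loci of finitely many nonzero elements of $V$. By Northcott's theorem, the remaining points lie in finitely many fibres of $(\lambda_1,\ldots,\lambda_m)$. Since $e\geq1$, our set is not dense.
\end{proof}

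\section{Proof of the main theorems}

We now combine Theorem \ref{thm:orbit} with Proposition \ref{prop:dioph}.

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Let $\Sigma\subset P(\OO_{K,S})$ be the set of points whose generic fibre has vanishing cohomology. It suffices to show that $\lambda(\Sigma)$ is finite. Indeed, $\OO_{K,S}^\times$ is finitely generated, so after rescaling $a_\mu$ takes finitely many values, and $\lambda$ and $a_\mu$ determine $\Delta$ up to finitely many choices.

Let $\overline Z$ be an irreducible component of the Zariski closure of $\Sigma$ in $P_{\Qbar}$. Then $\Sigma\cap\overline Z$ is dense in $\overline Z$, and every fibre over $\overline Z$ has vanishing cohomology. We assume that $\lambda$ is not constant on $\overline Z$ and derive a contradiction.

\emph{Step 1: the base.} Let $Q$ be a smooth variety whose function field is the algebraic closure of $\Qbar(\lambda_1,\ldots,\lambda_{\mu-1})$ in $\Qbar(\overline Z)$. After shrinking $Q$, the $\lambda_i$ are regular on $Q$, and there is a smooth dense open $Z\subset\overline Z$ with a morphism $Z\to Q$ which is a topological fibre bundle with connected fibres \cite[Corollaire 5.1]{Verdier}. Choose a compactification $\overline Q$ as in Section \ref{sec:dioph}, with divisor $H$, and let $R$ be the constant of Proposition \ref{prop:dioph}. Put $\Gamma=\pi_1(Z)$.

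\emph{Step 2: the covers.} Fix a prime $\ell$ and an element $q\in1+\ell\ZZ_\ell$ which is transcendental over $\QQ$. For $a\geq1$ we have $q^{\ell^a}\equiv1\bmod\ell^a$. So $\LL_q/\ell^a$ comes from the Kummer cover of degree $\ell^a$, and is a lisse sheaf on $\Gm$ over the ring $\OO_a=\OO_{K,S}[1/\ell,\zeta_{\ell^a}]$.

The construction of $\pi\colon Y^\circ\to P$ makes sense over $\ZZ$, and $Y^\circ$ is the complement of a relative smooth divisor in a smooth projective $P$-scheme. The sheaf $\LL_q/\ell^a$ is tamely ramified along this divisor. Hence $R^n\pi_!(\LL_q/\ell^a)$ is lisse on the whole of $P_{\OO_a}$; see \cite[Th.~finitude, Appendice, 1.3.3 and 2.4]{SGA}. This is where good reduction is used.

Over each connected component of $P_{\OO_a}$, choose a finite \'etale Galois cover which trivializes this sheaf. Let $Z^a\to Z$ be a connected component of its pull-back to $Z$, and let $\Gamma_a\subset\Gamma$ be the corresponding normal subgroup. By the Hermite--Minkowski theorem, all points of $Z^a$ above $\Sigma$ are defined over a single number field.

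Let $Q^a\to Q$ be the Galois cover that corresponds to the image of $\Gamma_a$ in $\pi_1(Q)$. There is a dominant morphism $Z^a\to Q^a$ over $\Qbar$. Consequently, for some number field $K'$, the points of $Q^a(K')$ at which all $\lambda_i$ are $S$-integral are Zariski dense. By Proposition \ref{prop:dioph}, it remains to show that, for $a$ large, each component $G$ of $H$ has at least $R$ components above it in the normalization $\overline{Q}{}^a$.

\emph{Step 3: a gap near $G$.} Some $\lambda_i$ has a pole along $G$. Let $k$ be the least index in $\{0,\ldots,\mu\}$ for which $\ord_G\lambda_k$ is minimal. Then $0<k<\mu$; put $j=\mu-k$. There is a dense open $G^\circ\subset G$ along which all $\lambda_i/\lambda_k$ are regular, and on which they vanish for $i<k$.

Let $y\in G^\circ(\CC)$. Choosing first $r$ large and then a small neighbourhood of $y$, we have on that neighbourhood
\[
\sum_{i\neq k}|\lambda_i/\lambda_k|^{1/\mu}\,r^{k-i}<1 .
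\]
This says that the term $a_kw^{\mu-k}$ dominates the other terms of $\Delta$ on the circle $|w|=r|a_\mu|^{1/\mu}$. By Rouch\'e's theorem, the circle contains no root and encloses exactly $j$ roots.

Hence $G^\circ(\CC)$ has a connected open neighbourhood $\mathcal N$ such that the preimage $Z_G\subset Z(\CC)$ of $\mathcal N\cap Q$ lies in the set $Z_j$ of Section \ref{sec:gap}. The set $Z_G$ is connected. Take the base point in $Z_G$ and let $\Gamma_G\subset\Gamma$ be the image of $\pi_1(Z_G)$. Then $\Gamma_G$ preserves $W_j$, formed with coefficients in $\QQ_\ell$.

On the other hand, the $\Gamma$-orbit of $W_j$ is infinite. To see this, choose a curve in $\overline Q$ which passes through a point of $G^\circ$ and meets $Q$, and a smooth curve $T\to Z$ dominating it. Let $0$ be a point at infinity of $T$ which maps into $G^\circ$. Then $k$ is also the least index for which $\ord_0\lambda_k$ is minimal. So the Newton polygon of $\Delta$ at $0$ has a vertex at $a_k$, which means that $v_j>v_{j+1}$. Now Theorem \ref{thm:orbit} applies.

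\emph{Step 4: counting components.} Let $\mathsf L$ be the stalk of $\mathbb H_q$ with coefficients in $\ZZ_\ell$, modulo torsion. The sheaf $\mathbb H_q/\ell^a$ injects into $R^n\pi_!(\LL_q/\ell^a)$, so $\Gamma_a$ acts trivially on $\mathsf L/\ell^a$. Therefore $\Gamma_a\Gamma_G$ preserves the image of $W_j\cap\mathsf L$ in $\mathsf L/\ell^a$. Any finitely many distinct translates of $W_j\cap\mathsf L$ have distinct images once $a$ is large. By Step 3,
\[
[\Gamma:\Gamma_a\Gamma_G]\longrightarrow\infty\qquad\text{as } a\to\infty .
\]

Since $Z\to Q$ is a fibre bundle with connected fibres, $\Gamma_G$ is the full preimage in $\Gamma$ of the image of $\pi_1(\mathcal N\cap Q)$ in $\pi_1(Q)$. So this index is the number of connected components of the preimage of $\mathcal N\cap Q$ in $Q^a$. By normality, it is also the number of connected components of the preimage of $\mathcal N$ in $\overline{Q}{}^a$.

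Each of these components surjects onto $\mathcal N$, and hence contains an irreducible component of the preimage of $G^\circ$. Thus the number of components above $G$ tends to infinity with $a$. As $H$ has finitely many components, this gives the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first check that the generic fibre has vanishing cohomology. By Kodaira vanishing and adjunction,
\[
h^{n-1,0}(D_0)-h^{n-1,0}(X)=h^0(\omega_X(1))-h^0(\omega_X).
\]
The right-hand side is positive, because a nonzero section of $\omega_X(1)$ does not vanish on a general hyperplane section. Since $\mathrm H^{n-1}(X)$ injects into $\mathrm H^{n-1}(D_0)$, we get $b_{n-1}(D_0)>b_{n-1}(X)$.

By Theorem \ref{thm:disc}, $\lambda$ takes finitely many values on our marked varieties. By Proposition \ref{prop:rigid}, they fall into finitely many isomorphism classes over $\CC$, hence over $\Qbar$. Now apply Lemma \ref{lem:twist} to the open subscheme of $P$ over which $\omega(2)\cong\omega(D)$ is relatively ample.
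\end{proof}

\section{Arbitrary and canonically polarized varieties}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Embed $X$ by the monomials of degree $m$ together with the two given sections. This produces a marked variety, whose ambient dimension and Hilbert polynomial depend only on $N$, $h$ and $m$.

In terms of the original embedding, $\omega(n+1)$ is nef on every geometric fibre by Mori's cone theorem, which holds for smooth projective varieties in any characteristic. So $\omega(2m)$ is relatively ample. On the generic fibre, $\omega(m)$ is globally generated by Kodaira vanishing and Castelnuovo--Mumford regularity. Thus both conditions of Theorem \ref{thm:main} hold.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bertini}]
If (2) holds, then Corollary \ref{cor:all} over $\OO_{K',S'}$ shows that the members of $\mathcal X$ fall into finitely many $\Qbar$-isomorphism classes. Lemma \ref{lem:twist} with $D=\emptyset$ gives (1).

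Conversely, assume (1) and choose finitely many representatives. On each of them choose, over $K$, a Lefschetz pencil in $|\omega^{\otimes rm}|$ and two smooth members. These finitely many choices have good reduction outside some $S'\supset S$. By Lemma \ref{lem:twist} we may enlarge $S'$ so that every member of $\mathcal X$ is isomorphic over $\OO_{K,S'}$ to one of the representatives. Such an isomorphism preserves $\omega^{\otimes rm}$, so it transports the two sections. This proves (2).
\end{proof}

\begin{thebibliography}{JLSZ23}

\bibitem[And96]{Andre} Y.~Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. \textbf{305} (1996), 205--248.

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BG06]{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

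\bibitem[BM72]{BM} B.~J.~Birch and J.~R.~Merriman, \emph{Finiteness theorems for binary forms with given discriminant}, Proc. London Math. Soc. (3) \textbf{24} (1972), 385--394.

\bibitem[CZ02]{CZ02} P.~Corvaja and U.~Zannier, \emph{A subspace theorem approach to integral points on curves}, C. R. Math. Acad. Sci. Paris \textbf{334} (2002), 267--271.

\bibitem[CZ04]{CZ04} P.~Corvaja and U.~Zannier, \emph{On integral points on surfaces}, Ann. of Math. (2) \textbf{160} (2004), 705--726.

\bibitem[Del77]{SGA} P.~Deligne, \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem[ELV23]{ELV} J.~Ellenberg, B.~Lawrence and A.~Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, Int. Math. Res. Not. (2023).

\bibitem[EV92]{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem[Fal83]{Fal83} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

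\bibitem[Fal02]{Fal02} G.~Faltings, \emph{A new application of Diophantine approximations}, in: A panorama of number theory, Cambridge University Press, 2002, 231--246.

\bibitem[GL96]{GL} O.~Gabber and F.~Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. \textbf{83} (1996), 501--606.

\bibitem[HTT08]{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

\bibitem[JL17]{JL} A.~Javanpeykar and D.~Loughran, \emph{Complete intersections: moduli, Torelli, and good reduction}, Math. Ann. \textbf{368} (2017), 1191--1225.

\bibitem[JLSZ23]{JLSZ} A.~Javanpeykar, S.~Lu, R.~Sun and K.~Zuo, \emph{Finiteness of pointed maps to moduli spaces of polarized varieties}, arXiv:2310.06784.

\bibitem[JSZ20]{JSZ} A.~Javanpeykar, R.~Sun and K.~Zuo, \emph{The Shafarevich conjecture revisited: Finiteness of pointed families of polarized varieties}, arXiv:2005.05933.

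\bibitem[KM23]{KM} T.~Kr\"amer and M.~Maculan, \emph{Arithmetic finiteness of very irregular varieties}, preprint, 2023.

\bibitem[Lev09]{Levin} A.~Levin, \emph{Generalizations of Siegel's and Picard's theorems}, Ann. of Math. (2) \textbf{170} (2009), 609--655.

\bibitem[Loo74]{Looijenga} E.~Looijenga, \emph{The complement of the bifurcation variety of a simple singularity}, Invent. Math. \textbf{23} (1974), 105--116.

\bibitem[LoS91]{LoS} F.~Loeser and C.~Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. \textbf{66} (1991), 458--503.

\bibitem[LS20]{LS} B.~Lawrence and W.~Sawin, \emph{The Shafarevich conjecture for hypersurfaces in abelian varieties}, arXiv:2004.09046.

\bibitem[LV20]{LV} B.~Lawrence and A.~Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. \textbf{221} (2020), 893--999.

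\bibitem[Sim93]{Simpson} C.~Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{26} (1993), 361--401.

\bibitem[Ver76]{Verdier} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976), 295--312.

\bibitem[Voi03]{Voisin} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[WW22]{WW} C.~Wei and L.~Wu, \emph{Hyperbolicity for log smooth families with maximal variation}, Int. Math. Res. Not. (2022).

\bibitem[Zan05]{Zannier} U.~Zannier, \emph{On the integral points on the complement of ramification-divisors}, J. Inst. Math. Jussieu \textbf{4} (2005), 317--330.

\end{thebibliography}

\end{document}
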